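# The probability that a random polynomial has no real zeros: exact asymptotics and the Poonen–Stoll conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polynomial of even degree $n$ with i.i.d. centred coefficients of finite, nonzero variance has no real zeros with probability $(C+o(1))n^{-3/4}$, where $0<C<\infty$. For every centred law in the domain of attraction of the normal law, the probability is $n^{-3/4}$ times a slowly varying function. This proves the Poonen–Stoll conjecture in full.

## 1. Introduction

Let $\xi,\xi_0,\xi_1,\dots$ be i.i.d., nondegenerate and of mean zero. Put
$$P_n(x)=\sum_{k=0}^n\xi_kx^k,\qquad p_n=\mathbb P(P_n\text{ has no real zero}),\qquad n\text{ even}.$$

**Previous results.**

- Poonen and Stoll [PS] conjectured that $p_n=n^{-b+o(1)}$, with a universal $b$, whenever $\xi$ is in the domain of attraction of the normal law. See also [DPSZ, §1].
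- Dembo, Poonen, Shao and Zeitouni [DPSZ] proved this when all moments are finite.
- Poplavskyi and Schehr [PoS] found $b=3/4$. FitzGerald, Tribe and Zaboronski [FTZ] derived this value from the Pfaffian structure of [MS], and obtained exact asymptotics for the infinite Gaussian power series.
- Ghosal and Mukherjee [GM] proved the conjecture for finite variance.

Thus the best known result is $p_n=n^{-3/4+o(1)}$ for finite variance. To my knowledge, the conjecture was open for infinite variance, and the order of magnitude of $p_n$ was not known for any law, even the Gaussian. A pure power law is predicted by the scaling arguments of [SM].

**New result.** Let
$$f(x)=\sum_{k\ge0}\xi_kx^k,\qquad I_n=\{x:0<|x|\le1-1/n\},\qquad E_n=\{f>0\text{ on }I_n\},\qquad u_n=\mathbb P(E_n).$$

**Theorem.** There is a universal constant $\kappa\in(0,\infty)$ with the following property. Let $\xi$ be centred and in the domain of attraction of the normal law, and let $\rho=\mathbb P(\xi=0)$.

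**(a)** The sequence $n^{3/8}u_n$ is slowly varying, and along even $n$
$$\mathbb P(P_n>0\text{ on }\mathbb R)\sim\kappa(1-\rho^2)u_n^2 .$$
Consequently $n^{3/4}p_n$ is slowly varying, and $p_n=n^{-3/4+o(1)}$.

**(b)** If $\mathbb E\xi^2<\infty$, then $n^{3/8}u_n\to W_\xi\in(0,\infty)$. Consequently
$$p_n\sim\kappa(1-\rho^2)\,(W_\xi^2+W_{-\xi}^2)\,n^{-3/4}.$$

No symmetry or density is assumed. We do not evaluate the constants, and we do not treat the probability of exactly $k\ge1$ real zeros.

**Method.** We use the idea by which Denisov, Sakhanenko, Terveer and Wachtel [DSTW], following [DW], treat random walks above square-root boundaries. They evaluate the harmonic function $V$ of the Gaussian model along the non-Gaussian walk and show that its one-step drifts are summable. The constant is then $W=\lim\mathbb EV$. The tail asymptotics follow by switching to the Gaussian model at a small fraction of the time horizon.

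Our state at time $m$ is the whole function $x^{-m}\sum_{k<m}\xi_kx^k$. This creates two difficulties. There is no formula for $V$, so in §3 we construct it from an inequality of Prékopa–Leindler type. There is also no killing time, because later coefficients can repair a negative value. In §4 we replace killing by a weight. Section 5 proves (a), and §6 sums the drifts to prove (b).

## 2. Notation and quoted results

Constants $c,C>0$ are absolute in §3 and may depend on the law of $\xi$ elsewhere. Let $I=(-1,1)\setminus\{0\}$. For real $M\ge m\ge2$, we have $|x|^m\ge1/4$ when $|x|\ge1-1/m$, and $|x|^{M-m}\le e^{1-M/m}$ on $I_m$.

For a real power series $h=\sum h_kx^k$, write $|h|_2$ and $\langle\cdot,\cdot\rangle$ for the $\ell^2$ norm and pairing of coefficients. For $s\ge1$ put
$$S_j^\pm(h)=\sum_{k<j}(\pm1)^kh_k,\qquad \|h\|_s=\sup_{j,\pm}\frac{|S_j^\pm(h)|}{1+j/s}.$$
Summation by parts gives
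$$|h(x)|\le\|h\|_s\Big(1+\frac1{s(1-|x|)}\Big),\qquad\text{so}\quad|h|\le2\|h\|_s\text{ on }I_s.\tag{1}$$
A polynomial $h$ also satisfies $|h|\le\max_{j,\pm}|S_j^\pm(h)|$ on $[-1,1]$.

Let $\mathcal C$ be the separable Banach space of continuous $\omega:[0,\infty)\to\mathbb R^2$ with $\omega(t)=o(t)$ at infinity, normed by $\sup_t|\omega(t)|_\infty/(1+t)$. Let $\omega_s[h]$ be the linear interpolation of $j/s\mapsto(S_j^+(h),S_j^-(h))$. Its norm is $\|h\|_s$. A *test function* is a 1-Lipschitz map $F:\mathcal C\to[1,2]$.

Let $G(x)=\sum g_kx^k$ have i.i.d. standard normal coefficients. We use Slepian's inequality, the Cameron–Martin formula, and the following three results.

**(A)** [FTZ] For some $c_0>0$, $\ \mathbb P(G>0\text{ on }I_n)\sim c_0n^{-3/8}$.

**(B)** [BDM, Theorem 2] Let $B$ be a sequence of independent Brownian motions, and let $H$ be bounded and Borel on $\mathbb R^{\mathbb N}$. Then
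$$\log\mathbb Ee^{H(B_1)}=\sup_U\mathbb E\Big[H\Big(B_1+\int_0^1U_t\,dt\Big)-\frac12\int_0^1|U_t|_2^2\,dt\Big],$$
where $U$ runs over predictable $\ell^2$-valued processes with $\int_0^1|U_t|_2^2\,dt<\infty$.

**(C)** [Sk, AG] There is a positive, nondecreasing, slowly varying sequence $\sigma_m$ such that the partial sums of $(\xi_k)$, normalised by $b_m=\sigma_m\sqrt m$, satisfy the functional central limit theorem and are bounded in $L^p$ for every $p<2$.

By Doob's inequality and Potter's bounds, the indices $j\ge Rm$ contribute at most $C_pR^{-1/3}$ in $L^p$ to $\|f\|_m/b_m$. Hence $\|f\|_m/b_m$ is bounded in $L^p$ for $p<2$. Treating even and odd indices separately, we also see that $\omega_m[f]/b_m$ converges in $\mathcal C$ to planar Brownian motion. So there are couplings with
$$f/\sigma_m=G+\eta,\qquad\|\eta\|_m/\sqrt m\to0\ \text{ in probability}.\tag{2}$$

## 3. The Gaussian harmonic function

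For $r\ge1$ define
$$\beta_r(x)=\frac{\sqrt r}{1+r(1-x^2)},\qquad\text{so that}\quad|\beta_r|_2^2=\frac r{2r+1}.$$

**Lemma 1.** For $2\le m\le n$ and $a,r\ge1$,
$$\mathbb P(G+a\sqrt m+6\beta_r>0\text{ on }I_n\setminus I_m)\le Ca^{3/4}(m/n)^{3/8}.$$

*Proof.* With $x=\tanh(t/2)$, the process $Y(t)=\sqrt{1-x^2}\,G(x)$ is stationary with covariance $\operatorname{sech}(t/2)$. The point $1-1/m$ corresponds to $t_m=\log(2m-1)$. By (A),
$$\mathbb P(Y>0\text{ on }[0,T])\asymp e^{-3T/16}.\tag{3}$$
Put $\phi_s(t)=\operatorname{sech}\frac{t-s}2$ and $\tau_s(t)=\tanh\frac{t-s}2$. Let $\gamma,\gamma'$ be standard normal, independent of each other and of $Y$. The identity $G\overset d=\gamma+xG$ and stationarity give $Y\overset d=\gamma\phi_s+\tau_sY$ for every $s$. We draw two consequences.

First, on $[0,T]$,
$$Y\overset d=\gamma\phi_{-1}+\tau_{-1}\big(\gamma'\phi_{T+1}+|\tau_{T+1}|Y\big).$$
If $\gamma,\gamma'\ge4$, the right side is at least $\tau_{-1}|\tau_{T+1}|(Y+2e^{-t/2}+2e^{-(T-t)/2})$. With (3), this proves the case $a=1$ of
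$$\mathbb P\big(Y+ae^{-t/2}+ae^{-(T-t)/2}\ge0\text{ on }[0,T]\big)\le Ca^{3/4}e^{-3T/16}.\tag{4}$$
For $a>1$, restrict to $[2\log a,\,T-2\log a]$. The bound is trivial if this interval is empty.

Second, the values of $\tau_sY$ on opposite sides of $s$ are negatively correlated. Let $\psi\ge0$ be continuous, $J_-\subset(-\infty,s-1]$ and $J_+\subset[s+1,\infty)$. Since $|\tau_s|>1/3$ on these sets, Slepian's inequality gives
$$\mathbb P(Y+\psi\ge0\text{ on }J_-\cup J_+)\le\mathbb E\prod_\pm\mathbb P\big(Y+3\psi+3|\gamma|\phi_s\ge0\text{ on }J_\pm\mid\gamma\big).\tag{5}$$

In the variable $t$, the barrier in the lemma is at most $Cae^{-(|t|-t_m)/2}+Ce^{-||t|-t_r|/2}$. Apply (5) with $s=0$. Each factor is at most
$$\mathbb P\big(Y+C(a+|\gamma|)e^{-(t-t_m)/2}+Ce^{-|t-t_r|/2}\ge0\text{ on }(t_m,t_n]\mid\gamma\big).$$
Discard an initial interval of length $2\log(a+|\gamma|)$, and the unit neighbourhood of $t_r$. Apply (5) with $s=t_r$, and then (4) on each remaining interval. The factor is at most $C(a+|\gamma|)^{3/8}(m/n)^{3/16}$. Square and integrate over $\gamma$. ∎

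A *profile* is a piecewise continuous function $Z:I\to\mathbb R$ that is bounded near $\pm1$. Define
$$\pi_n(Z)=\mathbb P(G+Z>0\text{ on }I_n),$$
$$N_m(Z)=1+\sup_{I\setminus I_m}\frac{|Z|}{\sqrt m},\qquad D_m(Z)=1+\sup_{I_m}\frac{\max(-Z,0)}{\sqrt m},\qquad w_m=N_m^{3/4}D_m^{-1/8}.$$
The value $D_m=\infty$ is allowed.

**Lemma 2.** Let $2\le m\le n$. Write $w=w_m(Z)$ and $\mu(X)=(n/m)^{3/8}\,\mathbb E[X;\,G+Z>0\text{ on }I_n]$. For all $r,s\ge1$:

1. $\mu(1)\le CN_m(Z)^{3/4}e^{-D_m(Z)}\le Cw$.
2. If $|\varphi|_2\le1$ and $|\varphi|\le3\beta_r$ on $I$, then $\mu(e^{|\langle G,\varphi\rangle|})\le Cw$.
3. If $|t|\le1$, then $(n/m)^{3/8}|\pi_n(Z+t\beta_r)-\pi_n(Z)|\le C|t|w$.
4. $\mu(\|G\|_s^4)\le Cs^2w$, and $\mu(\|G-x^\ell G\|_s^4)\le C(\ell^2+\ell s)w$ for even $\ell\ge0$.

*Proof.* Cameron–Martin gives
$$\mu(e^{\langle G,\varphi\rangle})=e^{|\varphi|_2^2/2}(n/m)^{3/8}\pi_n(Z+\varphi).\tag{6}$$
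For $x_0\in I_m$ take $\varphi=m^{-1/2}(1-x_0x)^{-1}$. Then $|\varphi|_2\le1$ and $|\varphi|\le\sqrt m$. On the event defining $\mu$, we have $\langle G,\varphi\rangle=G(x_0)/\sqrt m>-Z(x_0)/\sqrt m$. Part 1 follows from (6) and Lemma 1 by optimising over $x_0$. If $D_m(Z)=1$, use Lemma 1 directly.

For part 2, apply (6) and Lemma 1 to $\pm2\varphi$, and combine with part 1 by Cauchy–Schwarz. Part 3 follows from part 2 and (6).

Part 2 applies to $\varphi=r^{-1/2}\sum_{i\le k<i+r}(\pm x)^k$ for integer $r$. Thus $\mu(|S^\pm_{i+r}-S_i^\pm|^4)\le Cr^2w$. Dyadic chaining gives the same bound for $\max_{j\le r}|S^\pm_{i+j}-S^\pm_i|$. Summing over dyadic ranges of $j$ gives the first bound in part 4. Summing over blocks of length $\ell$ bounds the second quantity by $Cw\ell^2\sum_{i\ge0}(1+i\ell/s)^{-4}$. ∎

**Lemma 3.** Let $0\le a\le\sqrt n$. Then $\pi_n(a)\ge c((1+a^2)/n)^{3/8}$. If $n$ is even and $G_{<n}=\sum_{k<n}g_kx^k$, then also
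$$\mathbb P\big(a+G_{<n}\ge2\sqrt n\,x^n\text{ on }[-1,1]\big)\ge c\big((1+a^2)/n\big)^{3/8}.$$

*Proof.* For bounded $a$, the first claim follows from (A). For large $a$, put $m=a^2$. Slepian's inequality, (1) and (3) give
$$\pi_n(a)\ge c\,\mathbb P(\|G\|_m<\sqrt m/2)\,(m/n)^{3/8}.$$
The probability on the right has a positive limit by the invariance principle.

By Lemma 2(4), for a large absolute $R$ the event
$$\Omega=\{a+G>0\text{ on }I_n,\ \|G\|_n\le R\sqrt n\}$$
has probability at least $\pi_n(a)/2$. On $\Omega$ we have $|G-G_{<n}|\le8R\sqrt nx^n$ on $I_n$, and $|G_{<n}|\le8R\sqrt nx^n$ for $1-1/n\le|x|\le1$. Hence $a+G_{<n}\ge-8R\sqrt nx^n$ on $[-1,1]$.

The polynomial $\varphi=(16R+4)n^{-1/2}\sum_{k<n/2}x^{2k}$ is at least $(8R+2)\sqrt nx^n$ there. So $\Omega+\varphi$ lies in the required event. Both $|\varphi|_2$ and $|\langle G,\varphi\rangle|$ are bounded on $\Omega$, so $\mathbb P(\Omega+\varphi)\ge c\,\mathbb P(\Omega)$. ∎

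The next lemma is an infinite-dimensional case of an inequality of Cordero-Erausquin and Maurey [CM]. The proof is theirs, based on Borell's method. Put
$$\chi=1-\frac{\beta_r}{\sqrt r}=\frac{r(1-x^2)}{1+r(1-x^2)}.$$

**Lemma 4.** Let $H_1,\dots,H_4\ge0$ be bounded Borel functions of a formal power series. Suppose that for all $h,h'$,
$$H_1(h)H_2(h')\le H_3\big(\chi h+(1-\chi)h'\big)\,H_4\big((1-\chi)h+\chi h'\big).$$
Then $\mathbb EH_1(G)\,\mathbb EH_2(G)\le\mathbb EH_3(G)\,\mathbb EH_4(G)$.

*Proof.* Scale so that all $H_i\le1$. Replacing $H_1,H_2$ by $H_i\vee\delta^2$ and $H_3,H_4$ by $H_i\vee\delta$ preserves the hypothesis. So we may assume that each $\log H_i$ is bounded.

On the unit disc $\operatorname{Re}(1-x^2)>0$, so $|2\chi-1|\le1$. Multiplication by $2\chi-1$ is therefore a contraction of $\ell^2$. Given drifts $U_1,U_2$, put $U_3=\chi U_1+(1-\chi)U_2$ and $U_4=(1-\chi)U_1+\chi U_2$. Then
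$$|U_3|_2^2+|U_4|_2^2=\tfrac12|U_1+U_2|_2^2+\tfrac12|(2\chi-1)(U_1-U_2)|_2^2\le|U_1|_2^2+|U_2|_2^2 .$$
The four points $B_1+\int_0^1U_i\,dt$ are related as in the hypothesis. Apply (B) to each $\log H_i$. ∎

Let $\nu_n$ be the law of $\omega_n[G]/\sqrt n$ conditioned on $G>0$ on $I_n$.

**Proposition 5.** The limit $V(Z)=\lim_nn^{3/8}\pi_n(Z)$ exists for every profile. For every $\varepsilon>0$ there is $L$ such that, for all $m\ge2$, $n\ge Lm$, profiles $Z$ and test functions $F$,
$$\Big|n^{3/8}\mathbb E\big[F(\omega_n[G]/\sqrt n);\,G+Z>0\text{ on }I_n\big]-\nu_n(F)V(Z)\Big|\le\varepsilon m^{3/8}N_m(Z)^{7/4}D_m(Z)^{-1/8}.\tag{7}$$
Moreover, $\nu_n$ converges weakly to a probability measure $\nu$ on $\mathcal C$.

*Proof.* Fix $R$. For $i,j\in\{1,2\}$, take profiles with $N_{m_i}(Z_i)\le R$, horizons $n_j$, and test functions $F_j$. Set
$$M_{ij}=(n_j/m_i)^{3/8}\,\mathbb E\big[F_j(\omega_{n_j}[G]/\sqrt{n_j});\,G+Z_i>0\text{ on }I_{n_j}\big].$$
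Put $m=\max m_i$ and $n=\min n_j$. For $n\ge m$ the $M_{ij}$ are bounded, by Lemma 2. We claim that, uniformly in the data,
$$M_{11}M_{22}-M_{12}M_{21}\to0\qquad\text{as }n/m\to\infty.\tag{8}$$

Take $r=\sqrt{mn}$ and fix a small $\delta>0$. Call a series $h$ *regular* if $\omega_1[h]\in\mathcal C$ and
$$\|h\|_m\le\delta\sqrt r,\qquad\|h\|_n\le\delta n/\sqrt r,\qquad\|\chi h\|_{n_j}\le\delta\sqrt{n_j}\quad(j=1,2).$$
We have $1-\chi=\mathbb Ex^\ell$, where $\ell/2$ is geometric with mean $r$. Thus $\chi G$ is an average of the series $G-x^\ell G$, and Lemma 2(4) gives $\mu(\|\chi G\|_s^4)\le Crsw$ for $s\ge r$. By Markov's inequality, irregular series contribute $o(1)$ to each $M_{ij}$.

Suppose that $h_1,h_2$ are regular and $h_i+Z_i>0$ on $I_{n_i}$. Put $h_3=\chi h_1+(1-\chi)h_2$. For large $n/m$ we have $|Z_i|\le\delta\sqrt r$ on $I\setminus I_m$. We consider three regions.

- On $I_m$, (1) gives $h_3=h_1+(1-\chi)(h_2-h_1)>-Z_1-4\delta\beta_r$.
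- On $I_n\setminus I_m$, we have $h_3>-\chi Z_1-(1-\chi)Z_2\ge-Z_1-2\delta\beta_r$.
- On $I_{n_2}\setminus I_n$, we have $\beta_r\ge\sqrt r/3$, and (1) gives $|\chi h_i|\le4\delta\beta_r$. Hence $h_3=h_2+\chi(h_1-h_2)>-Z_1-14\delta\beta_r$.

So $h_3+Z_1+14\delta\beta_r>0$ on $I_{n_2}$. Also $\|h_3-h_2\|_{n_2}\le2\delta\sqrt{n_2}$. The same statements, with 1 and 2 exchanged, hold for $(1-\chi)h_1+\chi h_2$.

Apply Lemma 4, taking for $H_1,H_2$ the integrands of $M_{11},M_{22}$ restricted to regular series. Remove the terms $14\delta\beta_r$ by Lemma 2(3). We obtain
$$M_{11}M_{22}-o(1)\le(1+2\delta)^2(M_{12}+C_R\delta)(M_{21}+C_R\delta).$$
Exchanging $(n_1,F_1)$ with $(n_2,F_2)$ gives the reverse bound. This proves (8).

Now take $Z_2=0$ and $m_2=2$. If $F_1=F_2=1$, then $M_{21}$ and $M_{22}$ have the same positive limit by (A). So $M_{11}-M_{12}\to0$, which proves that $V$ exists, with uniform convergence. If $n_1=n_2$, $F_1=F$ and $F_2=1$, then (8) gives $M_{11}-\nu_n(F)M_{12}\to0$. This proves (7) when $N_m(Z)+D_m(Z)\le R$. For large $R$, the other profiles satisfy (7) by Lemma 2(1).

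Finally, let $\nu_n^\delta$ be the law of $\omega_n[G]/\sqrt n$ given $G+\delta\sqrt n>0$ on $I_n$. Apply (7) and Lemma 3 with $m=\delta^2n$. They show that the bounded Lipschitz distance between $\nu_n$ and $\nu_n^\delta$ is small for small $\delta$, uniformly in large $n$. We have
$$G(\pm e^{-u/n})=u\int_0^\infty e^{-ut}S^\pm_{\lceil nt\rceil}(G)\,dt .$$
Hence $\omega_n[G]/\sqrt n$ and $\inf_{I_n}G/\sqrt n$ converge jointly in law. So $\nu_n^\delta$ converges for all but countably many small $\delta$. Thus $(\nu_n)$ is Cauchy in a complete metric. ∎

## 4. General coefficients

For even $m$ define
$$f_m=\sum_{k<m}\xi_kx^k,\qquad Z_m=\frac{f_m}{\sigma_mx^m},\qquad v_m=\mathbb EV(Z_m),$$
$$D_m=D_m(Z_m),\qquad N_m=1+\frac4{b_m}\max_{j\le m,\pm}|S_j^\pm(f)|,\qquad T_m=1+\frac1{b_m}\Big\|\sum_{k\ge0}\xi_{m+k}x^k\Big\|_m,$$
$$a_m=\mathbb E[N_m^{7/4}D_m^{-1/8}],\qquad\hat a_m=m^{3/8}a_m .$$
Note that $N_m\ge N_m(Z_m)$. The variable $T_m$ is independent of $f_m$ and is bounded in $L^p$ for every $p<2$.

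For even $M\ge m$, (1) gives $|f_M-f_m|\le2b_mT_mx^m$ on $I_m$. Also $\sqrt{M/m}\le b_M/b_m\le CM/m$. Therefore
$$D_m\le C\big(T_m+(M/m)e^{-M/m}D_M\big)\le CT_mD_M.\tag{9}$$
Since $N_M\le C(M/m)N_mT_m$, it follows that $a_M\le Ca_m$ when $M/m$ is bounded.

For $m$ divisible by 8, put
$$e_m=\sqrt m\,x^{-m/2},\qquad[h]=\sup_I|h|/e_m .$$
The same estimates, between the scales $m/4$ and $m$, give
$$w_m(Z_m+h)\le C(T_{m/4}+[h])^{7/8}N_{m/4}^{3/4}D_{m/4}^{-1/8}.\tag{10}$$

The next lemma bounds the effect of moving a barrier. Obtaining anti-concentration from a small change of measure is in the spirit of [Ch].

**Lemma 6.** There is a sequence $\delta_m\to0$, equal to $Cm^{-1/6}$ if $\mathbb E\xi^2<\infty$, with the following property. Let $m\in8\mathbb N$ be large. Let $\Psi$ be a measurable functional of profiles, increasing in the pointwise order, with $0\le\Psi\le w_m$. Then, for deterministic $h,h'$,
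$$|\mathbb E\Psi(Z_m+h)-\mathbb E\Psi(Z_m+h')|\le C(1+[h])\,([h-h']+\delta_m)\,a_{m/4}.$$

*Proof.* Let $(\tilde\xi_k)$ be an independent copy of $(\xi_k)$, and put $d_k=\tilde\xi_k-\xi_k$. By the normal convergence criterion, $m\mathbb E[d_0^2;|d_0|\le tb_m]\sim2b_m^2$ for each $t>0$. So we can choose $y_m=o(b_m)$ such that
$$s^2:=\mathbb E[d_0^2;|d_0|\le y_m]\asymp b_m^2/m .$$
For finite variance, take $y_m$ constant. Put $\delta_m=(y_m/b_m)^{1/3}$.

Let $\delta_m\le\varepsilon\le1$. Let $J$ be the set of even integers in $[m/4,m/2)$, and put $\theta=4\varepsilon b_m/(|J|s^2)\asymp\varepsilon/b_m$. Independently for $k\in J$, exchange $\xi_k$ and $\tilde\xi_k$ with probability $\theta d_k\mathbf 1\{0<d_k\le y_m\}$. The new law has density
$$\mathcal L=\prod_{k\in J}\big(1-\theta d_k\mathbf 1\{|d_k|\le y_m\}\big),\qquad\mathbb E(\mathcal L-1)^2=(1+\theta^2s^2)^{|J|}-1\le C\varepsilon^2 .$$

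The total increase $\Delta$ of the coefficients has mean $2\varepsilon b_m$ and variance at most $2\varepsilon b_my_m$. So $\mathbb P(\Delta<\varepsilon b_m)\le2\varepsilon^2$. The exchange raises $Z_m$ by at least $(\Delta/b_m)e_m$. Hence
$$\mathbb E\Psi(Z_m+h+\varepsilon e_m)\le\mathbb E[\mathcal L\,\Psi(Z_m+h)]+\mathbb E[\Psi(Z_m+h+\varepsilon e_m);\Delta<\varepsilon b_m].$$
The triple $(\mathcal L,\Delta,T_{m/4})$ is independent of $f_{m/4}$. By (10) and Cauchy–Schwarz, the right side is at most
$$\mathbb E\Psi(Z_m+h)+C\varepsilon(1+[h])a_{m/4}.$$
Monotonicity now proves the lemma when $[h-h']\le1$. Otherwise it follows directly from (10). ∎

In particular, take $\Psi(Z)=\mathbb P(Z+f/\sigma_m>0\text{ on }I_m)$. This is at most $\mathbb P(2T_m\ge D_m(Z))\le Cw_m(Z)$. We obtain, for $\varepsilon\ge0$,
$$|\mathbb P(f\pm\varepsilon b_mx^m>0\text{ on }I_m)-u_m|\le C(\varepsilon+\delta_m)a_{m/4}.\tag{11}$$

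**Lemma 7.** For every $\varepsilon>0$ there is $L$ with the following property. For each fixed $L'\ge L$, all large $m\in8\mathbb N$, all $n\in[Lm,L'm]$ and all test functions $F$,
$$\big|n^{3/8}\mathbb E[F(\omega_n[f]/b_n);E_n]-\nu_n(F)v_m\big|\le\varepsilon\hat a_{m/4}.$$

*Proof.* By (2), write $f=f_m+\sigma_mx^m(G+\eta)$ with $(G,\eta)$ independent of $f_m$. Then $E_n=\{Z_m+G+\eta>0\text{ on }I_n\}$. Let $\tilde E=\{Z_m+G>0\text{ on }I_n\}$. Choose $\varepsilon_m'\to0$ so that the event $\mathcal B=\{\|\eta\|_m>\varepsilon_m'\sqrt m\}$ has probability $o(1)$.

On $E_n\cup\tilde E$ we have $D_m\le X:=2T_m+2\|G\|_m/\sqrt m$. By independence,
$$\mathbb P\big((E_n\cup\tilde E)\cap\mathcal B\big)\le a_m\mathbb E[X^{1/8};\mathcal B]=o(a_m).$$
Off $\mathcal B$, we have $|\eta|\le(1+L')\varepsilon'_m\sqrt m$ on $I_n$. Lemma 6, applied to a constant multiple of $\pi_n$, then gives $\mathbb P(E_n\triangle\tilde E)=o(a_{m/4})$.

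Off $\mathcal B$ we also have
$$\Big\|\frac f{b_n}-\frac G{\sqrt n}\Big\|_n\le\sqrt{\frac mn}\,N_m+\frac{\|G-x^mG\|_n}{\sqrt n}+o(1)\Big(1+\frac{\|G\|_n}{\sqrt n}\Big).$$
By Lemma 2, the integral of the right side over $\tilde E$ is at most $(CL^{-1/4}+o(1))(m/n)^{3/8}a_m$. Finally, apply (7) conditionally on $Z_m$. ∎

Using $F=1$ and the same $n$ for two values of $m$, we obtain
$$v_{m'}-v_m=o(\hat a_{m/4})\qquad\text{uniformly for }m\le m'\le2m\text{ in }8\mathbb N.\tag{12}$$

It remains to show that the error weight $\hat a_{m/4}$ is $O(v_m)$. Call powers of 2 *dyadic*. Put $A_m=m^{3/8}\mathbb ED_m^{-1/8}$ and $A_1=1$. We first need a crude lower bound.

**Lemma 8.** For every $\vartheta>0$, the sequence $m^\vartheta A_m$ is unbounded along dyadic $m$.

*Proof.* Call $m$ *good* if $f_m\ge b_mx^m$ on $[-1,1]$. Then $D_m=1$.

Every large even $m$ is good with positive probability. Indeed, for suitable $c,C$, both of the following types of pair have positive probability:
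$$\xi_{2i}\ge\xi_{2i+1}\ge c;\qquad\qquad\xi_{2i}\ge c,\quad-C\le\xi_{2i+1}\le0 .$$
Use the first type, except in a small fixed proportion of the pairs at the end, where we use the second. Then $S_j^\pm\ge0$ for all $j\le m$, and $S_m^\pm\ge c'm\ge b_m$. Summation by parts shows that $m$ is good.

Fix a dyadic $L\ge2$ and put $n=(L-1)m$. If $m$ is good and $b_m+\sum_{k<n}\xi_{m+k}x^k\ge b_{Lm}x^n$ on $[-1,1]$, then $Lm$ is good. By (2) and Lemma 3 with $a=\sqrt m/2$, the latter condition has probability at least $cL^{-3/8}$ for large $m$, with $c$ independent of $L$. So along $m=m_0L^i$ we have $m^\vartheta A_m\ge c'(cL^\vartheta)^i$. Choose $L$ with $cL^\vartheta>1$. ∎

**Proposition 9.** The sequence $n^{3/8}u_n$ is slowly varying. Along $m\in8\mathbb N$, we have $v_m\sim m^{3/8}u_m$ and $a_{m/4}=O(u_m)$. The law of $\omega_n[f]/b_n$ given $E_n$ converges to $\nu$.

*Proof.* All scales in Steps 1–3 are dyadic.

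*Step 1.* Put $T_1=1+|\xi_0|+|\xi_1|$ and $D_1=1$. Splitting the partial sums into dyadic blocks gives $N_M\le1+C\sum_{m<M}(m/M)^{1/2}T_m$. Jensen's inequality, (9), and the bound $\mathbb ET_m^{15/8}\le C$ give
$$\hat a_M\le C\sum_{m\le M}(m/M)^{1/8}A_m .$$
For $0<\vartheta\le1/16$, put $B_M=\max_{m\le M}(m/M)^\vartheta A_m$. Then $\hat a_M\le C_0B_M$, with $C_0$ independent of $\vartheta$.

*Step 2.* Let $M=Kn$ and $\varepsilon_K=Ke^{-K/2}$. On $\{D_M>e^{K/2}\}$, (9) gives $D_n\le C\varepsilon_KT_nD_M$. This event therefore contributes at most $C\varepsilon_K^{1/8}a_n$ to $\mathbb ED_M^{-1/8}$.

Choose $C_1$ with $\mathbb P(T_M\le C_1)\ge1/2$ for all $M$. If $D_M\le e^{K/2}$ and $T_M\le C_1$, then $f+C\varepsilon_Kb_nx^n>0$ on $I_n$. Independence and (11) give
$$\mathbb ED_M^{-1/8}\le2u_n+C(\varepsilon_K^{1/8}+\delta_n)a_{n/4}.$$
Let $\varepsilon=1/(16C_0)$. Choose $K$ large, then choose $L$ by Lemma 7, and put $C_2=2K^{3/8}$. For all large $M$,
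$$A_M\le C_2v_{M/(KL)}+\varepsilon\hat a_{M/(4K)}+\varepsilon\hat a_{M/(4KL)}.$$
Now fix $\vartheta$ with $(4KL)^\vartheta\le2$. Then $\hat a_m\le2C_0B_M$ for $M/(4KL)\le m\le M$. By (12), for all large $M$,
$$A_M\le C_2v_M+\tfrac12B_M,\qquad v_{2M}-v_M=o(B_M).\tag{13}$$

*Step 3.* By Lemma 8, there are arbitrarily large $M$ with $B_M=A_M$. For such $M$, (13) gives $B_M\le2C_2v_M$.

This inequality propagates from $M$ to $2M$. Indeed, together with (13) it gives $v_{2M}\ge2^{-\vartheta}v_M$. We have $B_{2M}=\max(A_{2M},2^{-\vartheta}B_M)$, and whichever term attains the maximum, $B_{2M}\le2C_2v_{2M}$. Hence $0<B_M\le2C_2v_M$ for all large dyadic $M$.

*Step 4.* By (12), $v_m\sim v_M$ uniformly for $m\in[M,2M]\cap8\mathbb N$. For these $m$ we also have $\hat a_{m/4}\le C\hat a_{M/4}\le Cv_m$. So $v_m$ is slowly varying, and the error in Lemma 7 is at most $C\varepsilon v_m$. All the assertions follow from that lemma and from $\nu_n\to\nu$. ∎

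## 5. Joining the two ends: proof of (a)

Let $Q=\{P_n>0\text{ on }\mathbb R\setminus\{0\}\}$ and $q_n=\mathbb P(Q)$. On $Q$, the equality $\xi_0=0$ forces $\xi_1=0$. Hence
$$\mathbb P(P_n>0\text{ on }\mathbb R)=q_n-\rho^2q_{n-2}.$$
It suffices to prove $q_n\sim\kappa u_n^2$. The statement about $p_n$ follows by applying this to $\xi$ and to $-\xi$.

Fix a large $K$ and choose $m\in8\mathbb N$ with $m\sim n/K$. Constants below do not depend on $K$. Extend each of the sequences
$$(\xi_0,\dots,\xi_{n/2})\qquad\text{and}\qquad(\xi_n,\xi_{n-1},\dots,\xi_{n/2+1})$$
by fresh independent coefficients. This gives independent copies $f',f''$ of $f$. Primes will mark the objects attached to them. Put $P_n^*(x)=x^nP_n(1/x)$ and
$$\Lambda_n=b_m^{-1}\min\{P_n(x):1-1/m\le|x|\le(1-1/m)^{-1}\}.$$
Then $Q=\{P_n>0\text{ and }P_n^*>0\text{ on }I_m\}\cap\{\Lambda_n>0\}$. We compare $Q$ with
$$\tilde Q=E_m'\cap E_m''\cap\{\Lambda_n>0\}.$$

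**The error.** Let $\Xi=N_m'+T_m'+N_m''+T_m''$. The coefficients of $P_n-f'$ and $P_n^*-f''$ vanish below degree $n/2$. Their partial sums $S_j^\pm$ are bounded by $Cb_m\Xi(K+j/m)$. Summation by parts gives, for large $n$,
$$|P_n-f'|+|P_n^*-f''|\le CKb_m\Xi|x|^{n/2}\le Ce^{-K/3}\,\Xi\,b_mx^m\qquad\text{on }I_m .$$
In particular $D_m',D_m''\le C\Xi$ on $Q\cup\tilde Q$. By independence,
$$\mathbb P(Q\cup\tilde Q,\ \Xi>e^{K/6})\le Ce^{-K/6}\,\mathbb E\big[\Xi^{5/4}(D_m'D_m'')^{-1/8}\big]\le Ce^{-K/6}a_m^2 .$$

On $(Q\triangle\tilde Q)\cap\{\Xi\le e^{K/6}\}$, both $f'$ and $f''$ exceed $-Ce^{-K/6}b_mx^m$ throughout $I_m$. At least one of them fails to exceed $+Ce^{-K/6}b_mx^m$ throughout $I_m$. By (11) and Proposition 9, we conclude that
$$|q_n-\mathbb P(\tilde Q)|\le C(e^{-K/6}+\delta_m)u_m^2.\tag{14}$$

**The main term.** Given $E_m'\cap E_m''$, the pair $(\omega_m[f']/b_m,\omega_m[f'']/b_m)$ converges to a pair $(\omega',\omega'')$ with law $\nu\otimes\nu$. By summation by parts and continuous mapping, $\Lambda_n$ converges in conditional law to
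$$\Lambda=\min_{\pm}\min_{|u|\le1}\Big(\int_0^{K/2}e^{-ut}\,d\omega'_\pm(t)+\int_0^{K/2}e^{-u(K-t)}\,d\omega''_\pm(t)\Big).$$
The integrals are defined by integration by parts. The law of $\Lambda$ does not depend on $\xi$.

To see that $\Lambda$ has no atom at 0, take Gaussian coefficients and $b_m=\sqrt m$. Let $\varphi=m^{-1/2}\sum_{k<m/2}x^{2k}$. Adding $16\varepsilon\varphi$ to $f'$ preserves $E_m'$ and raises $\Lambda_n$ by at least $2\varepsilon$. Cameron–Martin and Lemma 2(2), with $Z=0$, scale 2 and horizon $m$, give
$$\mathbb P(-\varepsilon<\Lambda_n\le\varepsilon\mid E_m'\cap E_m'')\le C\varepsilon$$
for small $\varepsilon$. Hence $\mathbb P(\Lambda=0)=0$.

Since $u_m^2\sim K^{3/4}u_n^2$, (14) now gives
$$\limsup_n|q_n/u_n^2-\kappa_K|\le CK^{3/4}e^{-K/6},\qquad\kappa_K=K^{3/4}\,\mathbb P(\Lambda>0).$$
Letting $K\to\infty$ shows that $q_n/u_n^2$ converges to the finite universal constant $\kappa=\lim_K\kappa_K$.

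**Positivity.** Take Gaussian coefficients again. For even $n$, the covariance $\sum_{k\le n}(xy)^k$ is positive for all real $x,y$. Slepian's inequality, the symmetry $P_n^*\overset d=P_n$, and Lemma 3 with $a=0$ give
$$q_n\ge\mathbb P(P_n>0\text{ on }[-1,1])^2\ge cn^{-3/4}.$$
By (A), $\kappa>0$. This proves (a). ∎

## 6. Summing the drifts: proof of (b)

Assume $\mathbb E\xi^2=1$. For large $m$ we may take $\sigma_m^2=\mathbb E[\xi^2;|\xi|\le\sqrt m]$. From now on $m$ is large and dyadic. Put
$$\lambda_m=\frac{\sigma_{2m}}{\sigma_m},\qquad\varepsilon_m=\mathbb E\min\big(m^{-1/2}|\xi|^3,\ m^{1/2}|\xi|\big).$$
The sequences $\lambda_m-1$ and $\delta_m$ are summable over dyadic $m$. So is $\varepsilon_m$, because splitting the sum at $m=\xi^2$ bounds it by $C\mathbb E\xi^2$.

**Lemma 10.** $|\mathbb EV(\lambda_mZ_{2m})-v_m|\le C(\varepsilon_m+\delta_m)v_m$.

**Lemma 11.** For $1\le\lambda\le2$, $\ |\mathbb EV(\lambda Z_m)-v_m|\le C(\lambda-1+\delta_m)v_m$.

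Apply Lemma 10 at scale $m$ and Lemma 11 at scale $2m$. They show that $|v_{2m}/v_m-1|$ is summable over large dyadic $m$. Hence
$$W_\xi=\lim_m\mathbb EV(Z_m)$$
exists in $(0,\infty)$. Proposition 9 and part (a) then prove (b). It remains to prove the two lemmas.

*Proof of Lemma 10.* For $0\le k\le m$, define
$$\Psi_k(Z)=\lim_n(n/m)^{3/8}\,\mathbb P(Z+x^kG>0\text{ on }I_n).$$
For even $k$, this equals $m^{-3/8}V(x^{-k}Z)$. For odd $k$, the limit exists by conditioning on $g_0$ and dominated convergence. By Lemma 2(1), the expressions under the limit are at most $Cw_m(Z)$. The functionals $\Psi_k$ are increasing and satisfy the harmonicity relation
$$\Psi_k(Z)=\mathbb E\Psi_{k+1}(Z+g_0x^k).\tag{15}$$
Define
$$\Phi_k(h)=\int_0^1\mathbb E\Psi_k(Z_m+h+\zeta\delta_me_m)\,d\zeta,\qquad\Gamma=\Gamma(h)=(1+[h])a_{m/4}.$$

*Step 1: two regularity properties.* By (10), $\Phi_k(h)\le C\Gamma$. Moreover,
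$$|\Phi_k(h')-\Phi_k(h)|\le C\Gamma\,[h-h'].\tag{16}$$
Indeed, put $\varepsilon=[h-h']$. If $\varepsilon\ge\delta_m$, use Lemma 6. Otherwise, let $\psi(t)=\mathbb E\Psi_k(Z_m+h+te_m)$. By monotonicity, the left side of (16) is at most
$$\frac{2\varepsilon}{\delta_m}\big(\psi(2\delta_m)-\psi(-\delta_m)\big),$$
and Lemma 6 applies again.

Next, let $\varphi\in x^k\ell^2$ with $[\varphi]\le1$. Then $t\mapsto\Phi_k(h+t\varphi)$ extends to an entire function satisfying
$$|\Phi_k(h+z\varphi)|\le C\Gamma(1+|z|)\,e^{|\varphi|_2^2(\operatorname{Im}z)^2/2}.\tag{17}$$
To see this, work at a finite horizon $n$. Cameron–Martin provides an entire extension whose modulus at $z$ is at most $e^{|\varphi|_2^2(\operatorname{Im}z)^2/2}$ times its value at $\operatorname{Re}z$. Bound that value by (10), and let $n\to\infty$ using Vitali's theorem.

*Step 2: smoothness in the next coefficient.* Fix $k<m$ and $h$, and put
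$$U(t)=\Phi_{k+1}(h+t\sqrt m\,x^k).$$
The direction $x^k$ is not in $x^{k+1}\ell^2$. We approximate it by directions that are, and interpolate between (16) and (17). A related interpolation idea appears in [BC].

For $0\le j\le\log_2m$, put $s=m2^{-j}$ and
$$R_s(x)=\frac{s(1-x^2)}{s(1-x^2)+x^2},\qquad\varphi_j=\sqrt m\,x^k(1-R_s^8).$$
The function $1-R_s=x^2/(s-(s-1)x^2)$ is a probability generating function with $|1-R_s|_2^2=1/(2s-1)$. So $|R_s|\le2$ on the unit disc. On $I$ we have $0\le R_s\le\min(1,s(1-x^2))$ and $|x|^{m/2}\le e^{-m(1-x^2)/4}$. Consequently
$$\varphi_j\in x^{k+1}\ell^2,\qquad|\varphi_j|_2\le C2^{j/2},\qquad[\varphi_j]\le1,\qquad[\sqrt m\,x^k-\varphi_j]\le C2^{-8j}.$$

Put $U_j(t)=\Phi_{k+1}(h+t\varphi_j)$. Use (16), and use (17) with Cauchy's estimate on discs of radius $2^{-j/2}$. On $[-2,2]$ we get
$$|U-U_j|\le C\Gamma2^{-8j},\qquad|U_j^{(4)}|\le C\Gamma2^{2j}.$$
On this interval, the elementary interpolation inequality
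$$\|\psi\|_{C^3}\le C\big(d^{-3}\|\psi\|_\infty+d\|\psi^{(4)}\|_\infty\big)$$
holds for $0<d\le1$. With $d=2^{-5j/2}$, it gives $\|U_{j+1}-U_j\|_{C^3}\le C\Gamma2^{-j/2}$. Hence $U_{\log_2m}$ has $C^3$ norm at most $C\Gamma$, and it differs from $U$ by at most $C\Gamma m^{-8}$ on $[-2,2]$.

Also $|U(t)|\le C\Gamma(1+|t|)$ for all real $t$. Taylor's theorem therefore gives numbers $c_0,c_1,c_2=O(\Gamma)$ such that, for all real $t$,
$$\big|U(t)-c_0-c_1t-c_2t^2\mathbf 1\{|t|\le1/\sigma_m\}\big|\le C\Gamma\big(\min(|t|^3,|t|)+m^{-8}\big).$$

*Step 3: the drift.* Both $\xi/b_m$ and $g_0/\sqrt m$ are centred. Their second moments, truncated at $1/\sigma_m$, are $1/m$ and $1/m+O(m^{-2})$ respectively. With (15), this gives
$$\big|\mathbb E\Phi_{k+1}(h+\xi x^k/\sigma_m)-\Phi_k(h)\big|\le C\Gamma(h)\,\frac{\varepsilon_m+m^{-1/2}}m .$$
Apply this with $h_k=\sigma_m^{-1}\sum_{i<k}\xi_{m+i}x^i$, which is independent of $Z_m$ and $\xi_{m+k}$. Since $[h_k]\le2T_m$, summing over $k<m$ gives
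$$|\mathbb E\Phi_m(h_m)-\Phi_0(0)|\le C(\varepsilon_m+m^{-1/2})a_{m/4}.$$
By Lemma 6, removing the average over $\zeta$ costs at most $C\delta_ma_{m/4}$. Finally, $x^{-m}(Z_m+h_m)=\lambda_mZ_{2m}$, and $m^{3/8}a_{m/4}\le Cv_m$ by Proposition 9. ∎

*Proof of Lemma 11.* Put $\varepsilon=\lambda-1$ and fix $n\ge m$. For a profile $Z$, let $Z^\circ$ equal $Z$ on $I_m$ and $\lambda Z$ on $I\setminus I_m$.

We have $|Z^\circ-Z|\le3\varepsilon N_m(Z)\beta_m$. Use Lemma 2(3) if $3\varepsilon N_m(Z)\le1$, and Lemma 2(1) otherwise. In both cases,
$$(n/m)^{3/8}|\pi_n(Z^\circ)-\pi_n(Z)|\le C\varepsilon N_m(Z)w_m(Z).$$
For $Z=Z_m$, the expectation of the right side is at most $C\varepsilon a_m$.

To compare $Z^\circ$ with $\lambda Z$, define for $i\ge1$
$$\Psi^{(i)}(Z)=(n/m)^{3/8}\,\mathbb P\big(G+Z^\circ>0\text{ on }I_n,\ \ i-1\le\|G\|_m/\sqrt m<i\big).$$
These functionals are increasing, and $\Psi^{(i)}\le Ci^{-4}w_m$ by Lemma 2.

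The inequality $G+\lambda Z>0$ is equivalent to $G/\lambda+Z>0$. When $\|G\|_m<i\sqrt m$, we have $|G/\lambda-G|\le2i\varepsilon\sqrt m$ on $I_m$. Hence
$$\sum_i\Psi^{(i)}(Z-2i\varepsilon\sqrt m)\le(n/m)^{3/8}\pi_n(\lambda Z)\le\sum_i\Psi^{(i)}(Z+2i\varepsilon\sqrt m).$$
Lemma 6 gives
$$(n/m)^{3/8}\big|\mathbb E\pi_n(\lambda Z_m)-\mathbb E\pi_n(Z_m^\circ)\big|\le C\sum_ii^{-4}(i\varepsilon+\delta_m)a_{m/4}\le C(\varepsilon+\delta_m)a_{m/4}.$$
Combine the two comparisons, let $n\to\infty$ by dominated convergence, and use $m^{3/8}a_{m/4}\le Cv_m$. ∎

This completes the proof of the theorem.
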